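\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Heegaard genus in polynomial time]{A polynomial-time algorithm to determine the Heegaard genus from a splitting of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each fixed $g$, we show that the Heegaard genus of a closed orientable 3-manifold can be computed in polynomial time from any of its genus $g$ Heegaard splittings. The algorithm also finds the prime decomposition and a splitting of minimal genus. In particular, the 3-sphere can be recognized in polynomial time from Heegaard diagrams of any fixed genus.
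\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Sintro}

A Heegaard splitting presents a closed orientable 3-manifold $M$ as two handlebodies glued along a surface, and the Heegaard genus $g(M)$ is the least genus of such a surface. Johannson's work on Haken manifolds and Li's work on atoroidal manifolds together show that this number is computable. See also \cite{La1} for manifolds with boundary.

\begin{theorem}[\cite{Jo2, Li1}]\label{Told}
There is an algorithm that computes the Heegaard genus of a closed orientable 3-manifold.
\end{theorem}

The proofs give no useful bound on the running time, and one cannot expect an efficient algorithm in general, since Bachman, Derby-Talbot and Sedgwick \cite{BDS2} proved that the problem is NP-hard. The genus of their manifolds grows with the size of the input. We show that large genus is the only obstacle.

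We describe a genus $g$ splitting by its gluing map, written as a product of powers of standard Dehn twists with binary exponents. One may equally give a Heegaard diagram by its normal coordinates, in binary. Thus the number of crossings in the diagram may be exponential in the size of the input.

\begin{theorem}\label{Tmain}
For every $g$ there is a polynomial-time algorithm which takes a genus $g$ Heegaard splitting of a closed orientable 3-manifold $M$, and produces the prime decomposition of $M$, the Heegaard genus of $M$, and a Heegaard splitting of $M$ of minimal genus.
\end{theorem}

There is no hypothesis on $M$, which may be reducible or toroidal. The summands and the final splitting are again described by gluing maps. The manifolds of genus zero and one give the following special case.

\begin{corollary}\label{Csphere}
For every $g$, one can decide in polynomial time whether a genus $g$ Heegaard diagram represents $S^3$. One can also decide whether it represents a lens space and, if so, which one.
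\end{corollary}

Recognition of $S^3$ is decidable \cite{Ru, Th}, lies in NP \cite{Iv, Schl}, and lies in co-NP \cite{Z, BS}. In genus two there is the wave algorithm of \cite{HOT}. We know of no earlier polynomial bound in any fixed genus $g\ge3$.

Theorem~\ref{Tmain} has two limitations. The degree of the polynomial may depend on $g$. Moreover, the algorithm for a given $g$ contains finitely many constants and tables, which we show to exist but do not calculate.

Our main tool is a \emph{template}. This is a fixed manifold together with some surfaces, called windows, along which it can be reglued, and some boundary tori, which can be Dehn filled. A Heegaard splitting is a template with one window. If a regluing has small distance in the curve graph, it factors into boundedly many regluings along smaller surfaces, and we pass to one of finitely many simpler templates. If all regluings have large distance and all slopes are long, we prove that the Heegaard genus depends only on a bounded amount of information (Theorem~\ref{Tgeneric}).

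Theorem~\ref{Tgeneric} belongs to a line of results which say that complicated gluings are respected by splittings of low genus. See \cite{Har, ST} for Heegaard surfaces, \cite{Li2} for other closed surfaces, \cite{JMM} for subsurfaces of a Heegaard surface, \cite{BDS1} for tori, and \cite{MR, RiS} for Dehn fillings. The closest are \cite{Li2} and \cite{JMM}, and a geometric counterpart is \cite{BMNS}. Our induction needs all these kinds of gluing at once, along surfaces that may have boundary and may be compressible. The proof uses Gabai's thin position \cite{Ga}, the surfaces of Culler and Shalen \cite{CS}, parallel arcs as in \cite{GL}, counts of saddles as in \cite{BaS, BCJTT}, and Johnson's distinction between spanning and splitting \cite{J}.

Section~\ref{Spre} contains preliminaries, and templates are defined in section~\ref{Stemp}. In sections \ref{Sess} and \ref{Scross} we estimate how a surface of bounded genus meets the fixed part of a template and its windows. Section~\ref{Sthin} combines these estimates to prove Theorem~\ref{Tgeneric}. In section~\ref{Salg} we show how to detect and factor a regluing of small distance in polynomial time. This includes a polynomial-time version of the projection to the disk set of Masur and Schleimer \cite{MS}. Section~\ref{Sproof} assembles the algorithm. We do not know whether the homeomorphism problem is also solvable in polynomial time in fixed genus.

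\begin{notation}
We write $\eta(Y)$ for a regular neighborhood of $Y$, $|Y|$ for its number of components, and $i(\cdot,\cdot)$ for geometric intersection number. The total genus of a surface is the sum of the genera of its components. If $S$ and $W$ are transverse surfaces, an arc of $S\cap W$ is \textbf{trivial in $W$} if it cuts off a disk from $W$. Curves on boundary tori are always taken to be straight in a flat metric. The letter $C$ denotes a positive constant, which may change from line to line. It depends only on the template or surface under discussion, and never on the parameter $p$ or the number $K$ introduced in section~\ref{Stemp}.
\end{notation}

\section{Curve graphs and level surfaces}\label{Spre}

We call a compact connected orientable surface $F$ \textbf{large} if it is not a sphere with at most three holes, and we set $\xi(F)=3\,\mathrm{genus}(F)+|\partial F|$. Elements of the mapping class group $\Mod(F)$ fix $\partial F$ pointwise. We fix a finite set of Dehn twists that generates $\Mod(F)$ and meets every conjugacy class of Dehn twists. A \textbf{word} is a product of powers of these twists, with binary exponents.

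The vertices of the curve graph of $F$ are the essential non-peripheral simple closed curves, which we just call curves. Edges join disjoint curves, or curves of least positive intersection number if $\xi(F)\le4$. The graph is Gromov hyperbolic \cite{MM} and has finitely many $\Mod(F)$-orbits of edges. Its metric satisfies $d(a,b)\le C\log(i(a,b)+2)$. We write $[a,b]$ for a geodesic. We treat an essential arc $a$ as a vertex by replacing it with a curve in $\partial\eta(a\cup\partial F)$. The inequality remains true for arcs.

A Morse function on a closed 3-manifold with $c_k$ critical points of index $k$ determines a Heegaard splitting of genus $c_1-c_0+1$. A \textbf{chain of genus at most $g$} is a finite union of regular level surfaces of a Morse function with $c_1-c_0+1\le g$. The level surfaces need not be connected.

\begin{lemma}\label{Lreglue}
Fix a chain of genus at most $g$ in $M$ and finitely many simple closed curves on it. If $M'$ is obtained by regluing along the chain by a product of powers of twists about these curves, then $M'$ has a splitting of genus at most $g$. A word for this splitting can be computed in polynomial time.
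\end{lemma}
\begin{proof}
Choose a generic gradient-like vector field, so that the spines of the two handlebodies miss the curves. The complement of the spines is a product $H\times\mathbb{R}$ foliated by flow lines, where $H$ is the Heegaard surface. A flow line meets each level of the chain at most once, and meets the levels in order. So regluing composes the gluing map of $H$ with the projected twists, in that order. Each projected twist is trivial or is a fixed conjugate of a generator.
\end{proof}

\begin{lemma}\label{Lsurger}
Let $\Sigma$ be a level in a chain of genus at most $g$, and let $D$ be a disk transverse to the chain with $D\cap\Sigma=\partial D$. Surger the other levels along their circles of intersection with $D$, and then surger $\Sigma$ along $D$. The result is a chain of genus at most $g$.
\end{lemma}
\begin{proof}
By working from innermost circles outward, we may suppose that the interior of $D$ misses the chain. Then $D$ lies in one of the layers $W$ into which the chain cuts $M$. By symmetry we may suppose that $\partial D$ is in the lower boundary $\partial_-W$. The handles in $W$ give a Heegaard surface $H$ of $W$, with one component in each component of $W$, and they contribute $\frac12(\chi(\partial_-W)-\chi(H))$ to $c_1-c_0$.

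Heegaard genus, relative to a partition of the boundary, is additive along disks (\cite{Ha, CG}; see also \cite{Sch}). So $W-\eta(D)$ has a Heegaard surface of Euler characteristic at least $\chi(H)+2$. Its lower boundary has Euler characteristic $\chi(\partial_-W)+2$. We can therefore build $W$ by attaching the 2-handle $\eta(D)$ first, without increasing $c_1-c_0$.
\end{proof}

\section{Templates}\label{Stemp}

\begin{definition}
A \textbf{template} $\T$ is a compact connected oriented 3-manifold $M_0$ whose boundary consists of tori, together with finitely many disjoint large surfaces in its interior. We call the tori \textbf{free tori} and the surfaces \textbf{windows}. A window may have boundary.

Let $X$ be $M_0$ with a product $F\times[0,1]$ removed for each window $F$. Then $\partial X$ consists of the free tori, the \textbf{sides} $F\times\{0\}$ and $F\times\{1\}$, and the union $P$ of the annuli $\partial F\times[0,1]$. A \textbf{parameter} $p$ consists of a word $\phi_F\in\Mod(F)$ for each window and a slope $\mu_T$, in binary, for each free torus $T$. We obtain a closed manifold $M(p)$ by gluing each $F\times[0,1]$ back, using $\phi_F$ on $F\times\{1\}$, and filling each $T$ along $\mu_T$.
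\end{definition}

The surface $\partial X$ is a chain in $M(p)$, and all other parameters arise by regluing along it. By Lemma~\ref{Lreglue}, there is a number $g=g(\T)$ with $g(M(p))\le g$ for all $p$. Until section~\ref{Sproof}, $g$ denotes this number.

A homeomorphism of $X$ that fixes $P$ and preserves each side and each free torus changes $p$ without changing $M(p)$. Regluing along a pair of pants amounts to twisting along three annuli, and twisting along an annulus is a Dehn surgery on its core. So whenever a pair of pants or an annulus appears as a window, we replace it by free tori.

The \textbf{complexity} of $\T$ consists of the list of the numbers $\xi(F)$ in decreasing order, the number of free tori, and the maximal number of disjoint non-parallel essential spheres in $X$. We compare these lexicographically, which gives a well-ordering. A set of parameters \textbf{reduces} if a polynomial-time procedure expresses each corresponding $M(p)$ as a connected sum of boundedly many manifolds, each of which is $S^2\times S^1$ or is given by a parameter for a template in a fixed finite list of templates of smaller complexity.

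Suppose that $X$ is irreducible and $P$ is incompressible. Compress each side maximally into $X$ and discard spheres. This splits off a relative compression body $V$ from each compressible side. Let $G$ be the union of the resulting incompressible surfaces, including the sides that were already incompressible. Let $X_1$ be the rest of $X$, and let $R\subset\partial X_1$ be the union of $G$ and the free tori. By an $I$-bundle in $X_1$ we mean an essential $I$-bundle that meets $R$ in its horizontal boundary. When we compare its horizontal boundary with a side, we ignore collars.

\begin{lemma}\label{Lreduce}
All parameters of $\T$ reduce in each of the following cases.
\begin{enumerate}
\item $X$ is reducible.
\item $P$ is compressible in $X$.
\item Neither (1) nor (2) holds, and $X_1$ contains a product $I$-bundle $B\times[0,1]$ such that $B\times\{0\}$ is a free torus or an incompressible side, and the two ends are not the two sides of one window.
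\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), surger $M_0$ along an essential sphere in $X$. In case (2), a component of $\partial F$ bounds a disk in $X$. We add the disk to $F$ and extend $\phi_F$ by the identity, which lowers $\xi(F)$.

In case (3), $B\times\{1\}$ is a free torus or lies in a component of $G$. If $B\times\{0\}$ is a side, this component comes from a different window, because compression raises the Euler characteristic. Choose $\psi\in\Mod(B)$ so that $\psi\times\mathrm{id}$ makes the parameter at $B\times\{0\}$ equal to the identity or to a fixed slope. Write $\psi$ as a word in twists about curves that miss the scars of the compressions on $B\times\{1\}$. Then $\psi\times\mathrm{id}$ extends over $X$, and its effect on the parameter at the other end is found by substitution. We have eliminated a window or a free torus.
\end{proof}

We call $\T$ \textbf{elementary} if it has no window and $X$ is closed, a solid torus, or the twisted $I$-bundle over the Klein bottle. We call $\T$ \textbf{reduced} if it is not elementary and Lemma~\ref{Lreduce} does not apply. From now on $\T$ is reduced. In particular $R$ is incompressible.

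\begin{definition}
A window $F$ is \textbf{fibered} if its two sides are the ends of a product $I$-bundle $J\subset X_1$. Passing through the window and then through $J$ gives a monodromy $\tau$, and we set $d_F(p)=\min_a d(a,\tau a)$. Each side of any other window has one of the following types and carries a set of curves $\A$.
\begin{enumerate}
\item It is \textbf{compressible}, and $\A$ is the set of curves that bound disks in $X$.
\item It is \textbf{twisted}, meaning that it is the horizontal boundary of a twisted $I$-bundle $J\subset X_1$. If $\sigma$ is the covering involution, then $\A=\{a: i(a,\sigma a)=0\}$.
\item Otherwise it is \textbf{rigid}, and $\A$ consists of one curve $e$, chosen in section~\ref{Sess} independently of $p$.
\end{enumerate}
Let $\A_0$ and $\A_1$ be the sets of the two sides, transported to $F$ by the gluing. We set $d_F(p)=d(\A_0,\A_1)$.
\end{definition}

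We use the characteristic decomposition of $(X_1,R)$ \cite{JS, Jo1}; see also \cite{Mo}. A minimal collection of essential annuli and tori cuts $X_1$ into \textbf{pieces} of three kinds: $I$-bundles, Seifert fibered spaces that meet $R$ in fibers, and \textbf{simple} pieces. A simple piece is an acylindrical pared manifold whose parabolic locus consists of its boundary tori and of the annuli in its boundary that come from $P$ or from the collection. Every essential map of an annulus into $(X_1,R)$ is homotopic into an $I$-bundle piece, a Seifert piece, or one of these annuli.

If a Seifert piece contains free tori and misses $G$, we choose one of these tori and call it \textbf{last}. All other free tori in Seifert pieces are \textbf{movable}. A movable torus $T$ is joined by a vertical annulus to $G$ or to a last torus. Fix a basis $r,r'$ of $H_1(T)$ for each free torus, with $r$ the fiber if $T$ is in a Seifert piece, and put $\|ur+vr'\|=|u|+|v|$. By twisting along the annuli we can arrange, in polynomial time, that on each movable torus either $\mu_T=r$ or $\mu_T=ur+vr'$ with $0\le u\le v$. We then call $p$ \textbf{normal}.

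\begin{definition}
A parameter $p$ is \textbf{$K$-generic} if it is normal, $d_F(p)\ge K$ for every window, and $\|\mu_T\|\ge K$ for every free torus. Given a constant $C_0$, the \textbf{type} of $p$ is the set of pairs $(T,\lambda)$ in which $\lambda$ is a slope on a free torus $T$ with $\|\lambda\|\le C_0$ and $i(\lambda,\mu_T)=1$.
\end{definition}

There are finitely many types. The next three sections prove the following theorem.

\begin{theorem}\label{Tgeneric}
For every reduced template there are constants $C_0$ and $K$ with the following property. If $p$ is $K$-generic, then $M(p)$ is irreducible, and it contains a chain of genus at most $g(M(p))$ such that
\begin{enumerate}
\item every window lies in the chain, and
\item for each free torus $T$, either $T$ is a component of the chain, or the core of the filling lies in the chain with a framing $\lambda$ satisfying $\|\lambda\|\le C_0$.
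\end{enumerate}
Consequently, $K$-generic parameters of the same type give manifolds of the same Heegaard genus.
\end{theorem}

The last assertion follows from the others. Let $p'$ have the same type as $p$. We change $\phi_F$ to $\phi'_F$ by regluing along $F$. If $T$ is in the chain, we change $\mu_T$ to $\mu'_T$ by regluing along $T$. Otherwise both slopes meet $\lambda$ once, and a power of the Dehn twist about the core changes one to the other. By Lemma~\ref{Lreglue} we have $g(M(p'))\le g(M(p))$, and equality follows by symmetry.

\section{Essential surfaces in a template}\label{Sess}

In this section we choose finitely many surfaces, independent of $p$, and bound their intersections with a surface of bounded genus.

\begin{lemma}\label{LCS}
Let $Y$ be a simple piece. Let $Q$ be the union of its parabolic locus and annular neighborhoods of some disjoint, non-parallel, non-peripheral curves in the rest of $\partial Y$. Either let $\gamma$ be a non-peripheral curve in $\partial Y-Q$ and set $Q'=Q$, or let $\gamma$ be a slope on a torus $T\subset Q$ and set $Q'=Q-T$. Then $Y$ contains a two-sided incompressible surface which misses $Q'$, is $\partial$-incompressible in $(Y,\partial Y-Q')$, and whose boundary meets $\gamma$ essentially.
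\end{lemma}
\begin{proof}
In the first case, temporarily add $\eta(\gamma)$ to $Q$. The double of $Y$ along $\partial Y-Q$ is a finite-volume hyperbolic manifold \cite{Mo}, and $\gamma$ lies on a cusp. Long Dehn fillings of that cusp alone \cite{Thu} give representations $\pi_1(Y)\to SL_2(\mathbb C)$ in which every loop in $Q'$ has trace $\pm2$. In these representations $\mathrm{tr}^2\gamma$ tends to $4$ without being equal to $4$. So there is a curve of characters on which the loops in $Q'$ have trace $\pm2$ and $\mathrm{tr}\,\gamma$ is not constant.

By \cite{CS}, a pole of $\mathrm{tr}\,\gamma$ gives an action of $\pi_1(Y)$ on a tree in which $\gamma$ has no fixed point and the group of each component of $Q'$ has one. Take a dual surface that misses $Q'$. Compressions, and $\partial$-compressions away from $Q'$, keep it dual to the action. So we may make it essential, and $\gamma$ cannot be isotoped off its boundary.
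\end{proof}

Let $\Theta$ be the union of the tori in the characteristic collection that have a piece with a last torus on one side and, on the other side, a piece of one of two kinds: a simple piece, or a Seifert piece that contains no free torus and is not the twisted $I$-bundle over the Klein bottle. We call this second side the \textbf{far side}. Cut $X_1$ along $\Theta$ to get $X_2$, and let $R_2$ be the union of $R$ and both copies of $\Theta$. We list two-sided surfaces $\Omega_1,\dots,\Omega_q$ in $X_2$ in the following order. They are allowed to intersect each other.

\smallskip\noindent
(a) First take each annulus of the characteristic collection. Next consider each torus in a Seifert piece that is a free torus, a rigid side, or a far side. Take an essential vertical annulus with one end on this torus and the other end on the same torus, on $G$, or on a free torus. Such an annulus exists. Indeed, the piece is not a solid torus or the twisted $I$-bundle over the Klein bottle, and if it is $T^2\times I$ then its other boundary torus meets $G$ in annuli.

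\smallskip\noindent
(b) Apply Lemma~\ref{LCS} repeatedly in the simple pieces, each time including in $Q$ the curves already obtained on the non-torus boundary. In this way we obtain a surface with a non-peripheral boundary curve on each rigid side that does not have one yet. For each far side in a simple piece we obtain a surface whose slope there differs from the fiber of the adjacent Seifert piece. For each free torus in a simple piece we obtain two surfaces with different slopes on it.

\smallskip\noindent
(c) Let $T$ be the last torus of a piece $Z$. A horizontal surface in $Z$ can be given any slopes, other than the fiber, on the tori of $\partial Z-T$. On a movable torus we prescribe $r'$. On a torus of $\Theta$ we prescribe the slope already obtained on the far side. On any other torus between $Z$ and a different piece $Z'$, we prescribe a fiber of $Z'$. Where $Z$ is glued to itself, we prescribe a slope that meets the two fibers in the same positive number of points, so that the surface closes up across that torus. After doubling the surface, we extend it into each $Z'$ by disjoint vertical annuli. These end on a free torus of $Z'$, unless $Z'$ is the twisted $I$-bundle over the Klein bottle, in which case they return to $\partial Z'$. Take the frontier of a neighborhood to make the result two-sided. It is essential, because its part in each piece is essential.

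\smallskip
If the list is empty, put $\Omega_1=\emptyset$. The boundary curves of the $\Omega_j$ on $G\cup\Theta$ are mutually disjoint. Let $\Lambda_0\subset G\cup\Theta$ consist of one curve from each non-peripheral isotopy class among them. For each rigid side we choose $e$ to be a component of $\Lambda_0$ on that side.

A component of $\partial\Omega_j$ is \textbf{old} if it is peripheral in $G$, or is parallel in $R\cup\Theta$ to a boundary curve of an earlier surface, or if $\Omega_j$ is of type (c) and the component lies on a movable torus. The other components are \textbf{new}. Let $R_j'$ be $R_2$ with neighborhoods of those curves of $\Lambda_0$ removed that come from $\Omega_1,\dots,\Omega_{j-1}$.

\begin{lemma}\label{Lannulus}
\begin{enumerate}
\item An essential arc in $\Omega_j$ with both ends on new curves is not homotopic rel endpoints into $R_j'$.
\item Consider a map of an annulus into $(X_2,R_j')$ whose spanning arc is not homotopic rel endpoints into $R_j'$. Suppose each of its boundary curves crosses a new curve of $\partial\Omega_j$ essentially. Then $\Omega_j$ is of type (c), and both boundary curves are multiples of the fiber on its last torus.
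\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\Omega_j$ is two-sided, incompressible and $\partial$-incompressible, and the pieces are $\pi_1$-injective.

In part (2), the boundary curves are not homotopic into $R_2-R_j'$. So if the annulus were homotopic into $R_2$, it would be homotopic into $R_j'$, contrary to hypothesis. Hence it is essential in $(X_2,R_2)$, and it can be homotoped into an $I$-bundle piece, a Seifert piece, or an annulus of the decomposition. Its boundary curves therefore do not cross the characteristic annuli or any curve in a simple piece. On each of the tori considered in (a), such a boundary curve is a multiple of the fiber, by the restrictions on the piece noted there. This excludes types (a) and (b). The new curves of a surface of type (c) all lie on its last torus.
\end{proof}

Now fix a $K$-generic parameter $p$, with $K$ large, and write $M=M(p)$. Let $L\subset M$ be the link formed by the boundaries of the windows and the cores of the fillings, and let $\Lambda=L\cup\Lambda_0$. Let $N$ be the exterior of $L$ and $E$ the exterior of $\Lambda$. The windows are properly embedded in $N$ and cut it into $X$.

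Let $U\subset E$ be obtained from $X_2$ by removing $\eta(\Lambda_0)$, which only dents the boundary, and removing the $I$-bundles $J$ of the twisted sides and fibered windows. We call the components of the frontier of $U$ in $E$ the \textbf{walls}. Each $\Omega_j$ lies in $U$, and after sliding its boundary it is properly embedded in $E$. Since $K$ is large, none of its boundary curves is a meridian of $\Lambda$.

\begin{definition}
A \textbf{test surface} is a two-sided surface $S$ properly embedded in $N$, of total genus at most $g$, whose boundary on each torus consists either of meridians of $L$ or of two longitudes. Here a longitude is any curve that meets a meridian once. Let $b_F=|\partial S\cap\partial F|$, let $b_T$ be the number of meridians of $\partial S$ on the free torus $T$, and put
\[ b=\sum_F b_F+\sum_T b_T,\qquad x=g+b+1. \]
Whenever we consider $S\cap E$, we assume that $S$ meets each component of $\eta(\Lambda_0)$ in meridian disks or in one annulus bounded by longitudes. We then put $n_j=|\partial(S\cap E)\cap\partial\Omega_j|$. We let $y$ be the total intersection number of $\partial(S\cap E)$ with the longitudes of $\Lambda_0$ given by $G\cup\Theta$.
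\end{definition}

On a movable torus, the slope of $\partial S$ is $\mu_T$ or meets $\mu_T$ once. Since $p$ is generic, this slope has the form $ur+vr'$ with $0\le u\le v$, so its norm is at most twice its intersection number with the fiber. Every other free torus carries two different slopes of the $\Omega_j$. Writing $\nu_T$ for the slope of $\partial S$ on $T$, we get
\begin{equation}\label{Elength}
y+\sum_T|\partial S\cap T|\,\|\nu_T\|\le C\sum_jn_j.
\end{equation}
Cap off those boundary circles of $S\cap U$ that bound disks in the frontier of $U$ in $N$. Let $z$ be the sum of $\max(-\chi,0)$ over the resulting components.

\begin{lemma}\label{Lcount}
Suppose that $S\cap E$ is transverse to $\Omega_j$ and to the walls, with no arc of intersection trivial in any of them. Then $n_j\le C(x+z+n_1+\dots+n_{j-1})$.
\end{lemma}
\begin{proof}
Put $w=x+z+n_1+\dots+n_{j-1}$. Since there are no trivial arcs in the walls, $\partial(S\cap U)$ forms no bigon with a new curve. In particular the capped circles miss $\Omega_j$. Let $S_0$ be the capped surface, which maps to $X_2$. Mark the points where $\partial S_0$ crosses $\partial R_j'$. There are at most $Cw$ marked points, and at most $Cw$ arcs of $S\cap\Omega_j$ have an end on an old curve.

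Consider the remaining arcs. By Lemma~\ref{Lannulus}(1), none of them cuts off an unmarked disk from $S_0$. By Lemma~\ref{Lannulus}(2), none of them lies in an unmarked annulus component that misses the free tori. So they fall into at most $Cw$ families of arcs that are parallel in $S_0$ across unmarked rectangles. It suffices to bound the size of a family by a constant.

Orient the arcs of a family coherently. If the family is large enough in terms of $\Omega_j$, it contains two arcs $a_1\ne a_2$ that are parallel in $\Omega_j$ as oriented arcs, and at which the family crosses $\Omega_j$ in the same direction. The rectangles $A_S\subset S_0$ and $A_\Omega\subset\Omega_j$ between them form a singular annulus in $(X_2,R_j')$ with spanning arc $a_1$. Each of its boundary curves consists of an arc of $\partial S_0$ and an arc of a new curve. The first arc forms no bigon with the new curve, and leaves and returns on opposite sides. So the boundary curve crosses the new curve essentially. By Lemma~\ref{Lannulus}, both boundary curves are multiples of the fiber on a last torus $T$.

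Along $a_1$, let $\mathbf u$ be tangent to $S$ and point into $A_S$, and let $\mathbf v$ be tangent to $\Omega_j$ and point away from $A_\Omega$. At each end of $a_1$, the class of the boundary curve in the flat torus $T$ is a positive combination of $\mathbf u$ and $\mathbf v$. The frames $(\mathbf u,\mathbf v)$ at the two ends give opposite orientations of $T$, because $a_1$ enters the manifold at one end and leaves it at the other. So the two classes lie in adjacent open quadrants of the axes given by $\partial S$ and $\partial\Omega_j$. They cannot be proportional, which is a contradiction.
\end{proof}

\section{Surfaces that cross a window}\label{Scross}

A \textbf{sweepout} of a window $F$ is a product $F\times[0,1]\subset N$, with $\partial F\times[0,1]\subset\partial N$, whose levels $F_s$ are parallel to the window. The sweepouts will be disjoint from each other and from $U$. Let $S$ be a test surface. If $F_s$ is transverse to $S$, we call it regular, and we let $c_s$ be the set of essential arcs and essential non-peripheral circles of $S\cap F_s$. We say that $S$ \textbf{splits} $F$ if $c_s\ne\emptyset$ for every regular level. We consider the following conditions.

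\begin{enumerate}
\item[(C1)] $\partial S$ meets $\partial F\times[0,1]$ in vertical arcs. The function $s$ on $S$ has finitely many critical points, each non-degenerate or of birth-death type, with at most two on any level.
\item[(C2)] No arc of $S\cap F_s$ is trivial in a regular level $F_s$.
\item[(C3)] Near a rigid end, $S\cap F_s$ meets a copy of $e$ in at most $y$ points. Near a compressible or twisted end, $c_s$ lies within distance $C$ of $\A$. If $F$ is fibered, then the sets $c_s$ near the two ends lie within distance $C$ of each other, when compared through $J$, provided both are non-empty.
\end{enumerate}

\begin{lemma}\label{Lends}
Let $S$ be one test surface, or let it range over a compact family of regular level surfaces of a function. The sweepouts can be chosen so that every $S$ satisfies (C1), and so that (C3) holds whenever (C2) and the following condition hold:
\begin{enumerate}
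\item[$(*)$] $\partial S$ meets two components $l,l'$ of $\partial F$ in the same number of points if they are joined by a vertical annulus of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
We describe the ends. At a rigid side, the end is a copy of the side pushed slightly into the window. It contains a copy of $e$ close to $\partial\eta(e)$.

At a compressible side, the end is the frontier of a thin neighborhood of a spine of $V$, which consists of $V\cap G$ and a graph. We make the tube around an edge so thin that each $S$ misses one of its meridians. For a family of levels, it suffices that two meridians have disjoint ranges of heights.

At a twisted side, let $\bar F$ be the zero section of $J$. Slide each component of $\partial\bar F$ along its vertical annulus to one of the two ends, say $l$. The frontier of a thin neighborhood of $\bar F$ has two boundary curves near $l$. We keep one on $\partial\eta(l)$ and join the other to $\partial\eta(l')$ by a collar parallel to the vertical annulus. This gives the end. By (C2) and $(*)$, all arcs of $S$ in a collar are spanning arcs. We may assume that each $S$ has at most one tangency with $\bar F$. If the neighborhood is thin enough, then $S\cap F_s$ agrees with the preimage of $S\cap\bar F$, up to isotopy, outside the collars and two small disks. So $i(a,\sigma a)\le C$ for all $a\in c_s$. Such $a$ form finitely many orbits under the homeomorphisms lifted from $\bar F$, and these preserve $\A$. Hence $d(a,\A)\le C$.

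For a fibered window, let $F_0$ be one side. We continue the sweepout through the window and through $J$, until $F_1$ consists of a close parallel copy of $F_0$ and collars along the vertical annuli. The argument for a twisted side applies again.

Finally, a small generic perturbation gives (C1), by Cerf theory as in \cite{RuS}.
\end{proof}

Choose one or more regular levels in each window. The products between consecutive levels of one window are called \textbf{slabs}, and the rest of $N$ is a copy of $X$. Let $m$ be the number of essential circles of $S$ on the chosen levels that bound disks in this copy of $X$. Cut $S$ along the levels and, if desired, along the frontier of $U$ in $N$. Cap off the circles that are trivial in the cutting surfaces, and discard spheres. For each resulting \textbf{patch} $A$, define
\[\iota(A)=-\chi(A)+\tfrac14(\text{number of corners of }A),\]
where the corners are the points at which cutting arcs meet $\partial N$.

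\begin{lemma}\label{Lcut}
Suppose $\partial S$ meets the slabs in vertical arcs. Then the sum of $\iota(A)$ over the patches with $\iota(A)>0$ is at most $C(x+m)$. In particular $z\le C(x+m)$.
\end{lemma}
\begin{proof}
The function $\iota$ is additive under cutting. Surgery along trivial circles does not increase the total genus or change $\partial S$. So the sum of $\iota$ over all patches is at most $2g+|\partial S|\le Cx$.

A patch with $\iota<0$ is a disk with no corner or with two corners. In a slab the number of corners of a patch is a multiple of four, and outside the slabs there are at most $Cb$ corners. So there are at most $Cb$ disks with two corners. The boundary of a disk with no corner is an essential circle on a cutting surface, on $P$, or on a free torus. The ends of a slab are incompressible in the slab, and $P$, the free tori and the frontier of $U$ are incompressible in $X$. So there are at most $2m$ such disks.
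\end{proof}

\begin{lemma}\label{Lcross}
Suppose $K$ is large and $S$ satisfies (C1)--(C3) in every window. Then
\begin{enumerate}
\item one level can be chosen in each window so that $m\le y/K$, and
\item if $S$ splits $F$, then $K\cdot\max(b_F,1)\le C(x+y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (C1), the sets $c_s$ just before and just after a critical level have bounded intersection number. So if $S$ splits $F$, the sets $c_s$ form a path in the curve graph with steps of length at most $C$.

(1) A circle counted by $m$ belongs to the set $\A$ of a compressible side. So any level will do if $F$ has no compressible side, and a level with $c_s=\emptyset$ will do if $S$ does not split $F$. Suppose that $S$ splits $F$ and that side $0$ is compressible. If side $1$ is compressible or twisted, the path runs from near $\A_0$ to near $\A_1$, and we choose a level that is far from both. If side $1$ is rigid, we choose a level near that end. Each curve of $\A_0$ has distance at least $K$ from $e$, so it meets $e$ at least $K$ times. Hence the chosen level contains at most $1/K$ times as many such curves as points of $S\cap e$. Now sum over the windows.

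(2) Put $\rho=(x+y)/\max(b_F,1)$, so that $\rho\ge1$. At a rigid end, some member of $c_s$ meets $e$ at most $2\rho$ times. If $b_F>0$, this follows by averaging over the $b_F/2$ arcs. Thus the path begins within $C\rho$ of $\A_0$ and ends within $C\rho$ of $\A_1$. If $F$ is fibered, its ends are at distance at least $K-C$.

Let $C_1$ be a constant much larger than the step length. By following the distance from $\A_0$, or from the start of the path if $F$ is fibered, we find regular levels $s_0<\dots<s_n$ such that
\[ n\ge K/C-C\rho,\qquad d(c_{s_k},c_{s_{k+1}})>C_1, \]
and no $c_{s_k}$ contains a curve from the set $\A$ of a compressible side. We use these levels in $F$ and the levels from (1) in the other windows. By Lemma~\ref{Lcut}, the total of $\iota$ over the $n$ slabs is at most $C(x+y)$. Every patch in a slab has $\iota\ge0$.

Suppose $b_F>0$. No patch in a slab is a rectangle, since its two horizontal sides would be isotopic arcs in $c_{s_k}$ and $c_{s_{k+1}}$. For every other patch, $\iota$ is at least one eighth of the number of corners. A slab has $2b_F$ corners, so $nb_F\le C(x+y)$.

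Suppose $b_F=0$, and suppose all patches in some slab are annuli. Then each curve of $c_s$ in that slab is isotopic to a boundary curve of its annulus, so it belongs to $c_{s_k}\cup c_{s_{k+1}}$. This is impossible, because the steps of the path are much shorter than $C_1$. So each slab contains a patch with $\iota\ge1$ or a closed torus. There are at most $g$ tori, and hence $n\le C(x+y)$.

In both cases $n\le C\rho$, and therefore $K\le C\rho$.
\end{proof}

\begin{proposition}\label{Ptaut}
Let $S_1,\dots,S_q$ be test surfaces whose intersections with $\partial E$ are isotopic. Suppose that each $S_j$ satisfies the hypothesis of Lemma~\ref{Lcount} for $\Omega_j$, and satisfies (C1) and (C2) for sweepouts chosen as in Lemma~\ref{Lends}. If $K$ is large enough, then $b=0$, $y\le C$, and no $S_j$ splits a window.
\end{proposition}
\begin{proof}
The numbers $b$, $x$, $y$ and $n_1,\dots,n_q$ are the same for all the surfaces. A vertical annulus of $J$ that joins different components of $L$ is a wall, so it meets $S_j$ in no trivial arc. This gives $(*)$ and hence (C3). By Lemmas \ref{Lcount}, \ref{Lcut} and \ref{Lcross}(1),
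\[ n_j\le C(x+y/K+n_1+\dots+n_{j-1}). \]
By induction, $\sum n_j\le C(x+y/K)$. For large $K$, inequality \eqref{Elength} now gives $y\le Cx$ and $Kb_T\le Cx$. If $b_F>0$, then $S_j$ splits $F$ by (C2), and Lemma~\ref{Lcross}(2) gives $Kb_F\le Cx$. Adding, we get $Kb\le C(g+b+1)$. For large $K$ this forces $b=0$. Then $x$ and $y$ are bounded, and Lemma~\ref{Lcross}(2) shows that no window is split.
\end{proof}

\section{Moving the windows into level surfaces}\label{Sthin}

Let $f:M\to[0,1]$ be a sweepout function for a Heegaard splitting of minimal genus. Thus $f^{-1}(0)$ and $f^{-1}(1)$ are spines, and the other levels $H_t$ are Heegaard surfaces. We consider positions of $\Lambda$ off the spines in which each component either is \textbf{level}, meaning that it lies in some $H_t$, or has only non-degenerate critical points. We require all critical points and level components to have distinct heights. The width is the sum, over these heights, of the number of transverse points of $\Lambda\cap H_t$. A position is \textbf{thin} if it minimizes first the number of critical points and then the width.

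An arc of $\Lambda-H_t$ is \textbf{high} if it lies above $H_t$ and can be isotoped into $H_t$, rel endpoints and in the complement of the rest of $\Lambda$. \textbf{Low} arcs are defined symmetrically.

\begin{lemma}\label{Lthin}
Suppose $\Lambda$ is thin.
\begin{enumerate}
\item If $H_t$ contains a component of $\Lambda$, there is no high or low arc for $H_t$.
\item If $H_t$ is transverse to $\Lambda$, a high arc and a low arc cannot be isotoped simultaneously to arcs in $H_t$ with disjoint interiors.
\end{enumerate}
\end{lemma}
\begin{proof}
A high arc has just one critical point, since otherwise the isotopy would remove some. Moving a maximum down past another maximum leaves the width unchanged, while moving it past a minimum or a level component lowers the width. This proves (1). It also proves (2) when the two arcs have no common endpoint. If they have one, a maximum and a minimum cancel. If they have two, the component can be made level.
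\end{proof}

A level component of $\partial F$ is \textbf{well framed} if its framings from $F$ and from the level surface agree. Among all thin positions we choose one with as many well framed components as possible.

\begin{lemma}\label{Llevel}
If $K$ is large, then every component of $L$ is level, the boundary components of all windows are well framed, and every $H_t$ meets $\Lambda_0$ in at most $C$ transverse points.
\end{lemma}
\begin{proof}
We produce the surfaces needed in Proposition~\ref{Ptaut} in two situations.

\smallskip\noindent
\emph{Case a. The surface $H_t$ contains a component $l$ of $\Lambda$.}

Compress $H_t\cap E$ maximally in $E$, and call the result $S_E$. Suppose that an arc of intersection with some transverse surface $W\subset E$ is trivial in $W$, and take an outermost one. If its ends are on meridians, the disk it cuts off isotopes an arc of $\Lambda-H_t$ into $S_E$. We can move that arc off the scars of the compressions and into $H_t$, contrary to Lemma~\ref{Lthin}(1).

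So its ends are on the two longitudes of $l$. After removing circles of intersection from the disk, we have a $\partial$-compression along $\partial\eta(l)$. One further surgery splits off from $S_E$ an annulus parallel into $\partial\eta(l)$. In this event we discard the annulus and call $l$ \textbf{flexible}. Together with $H_t\cap\eta(l)$, the annulus bounds a solid torus that misses $\Lambda-l$ and has $l$ as a longitude. Any other longitude of this solid torus can be moved off the scars and into $H_t$. So a flexible component can be made level at the same height with any framing.

In either event, we now have a surface with no trivial arc in any transverse $W$. Completing it in $\eta(\Lambda_0)$ gives a test surface $S$, and Proposition~\ref{Ptaut} applies with every $S_j=S$. Thus $b=0$ and $y\le C$. Now suppose $l\subset\partial F$. If $l$ is not flexible, it is well framed because $b_F=0$. If it is flexible, it is well framed by our choice of position.

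\smallskip\noindent
\emph{Case b. A minimum of $\Lambda$ is followed by a maximum, with no critical point or level component between them.}

Let $t$ range over a compact interval that begins just above the minimum and ends just below the maximum. Choose sweepouts for this family by Lemma~\ref{Lends}. Fix $j$, and let $\mathcal W$ consist of all levels of the sweepouts, two parallel copies of each wall, and two parallel copies of $\Omega_j$. Add to $\mathcal W$ a small disk hanging from the maximum and a small disk standing on the minimum, so that they cut off a high arc at the top of the interval and a low arc at the bottom. After turning the other surfaces around $\Lambda$ near these two points, we may suppose that all members of $\mathcal W$ are disjoint.

Call $t$ high if some arc along which $H_t$ meets a member of $\mathcal W$ transversely cuts off a disk whose remaining boundary runs along a single arc of $\Lambda-H_t$ above $H_t$. Define low values similarly. The sets of high and low values are open and non-empty. A high disk and a low disk at the same height would be disjoint, so the two sets are disjoint by Lemma~\ref{Lthin}(2). Hence some $t_j$ is neither high nor low.

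Then $H_{t_j}$ has no trivial arc in any member of $\mathcal W$ transverse to it. By general position it has at most one tangency with the copies of the walls and of $\Omega_j$, so it is transverse to one copy of each. Proposition~\ref{Ptaut} applies to the surfaces $S_j=H_{t_j}\cap N$, and again $b=0$ and $y\le C$.

\smallskip
Call an interval of heights thick if it runs from a minimum to a maximum and contains no other critical point. By the two cases, the levels in a thick interval cross $L$ nowhere and cross $\Lambda_0$ at most $C$ times. From any level that crosses $\Lambda$, one reaches a thick interval by moving up past minima or down past maxima. This never lowers the number of crossings with any component, so the lemma follows.
\end{proof}

If $H_t$ meets a regular level $F_s$ only in trivial and peripheral circles, then exactly one component of $F_s-H_t$ is not contained in a disk or a collar. We say that $F_s$ is \textbf{mostly above} or \textbf{mostly below} $H_t$ according to the position of this component.

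\begin{lemma}\label{Lspan}
For each window $F$ there is a non-empty open set of $t$ for which one level of a sweepout of $F$ is mostly above $H_t$ and another is mostly below $H_t$.
\end{lemma}
\begin{proof}
Perturb each level component of $\Lambda_0$ so that it has two critical points. By Lemma~\ref{Llevel}, we may extend the levels $F_s$ to $L$ so that they are transverse to the surfaces $H_t$ along their boundary. Fix one level in each window, transverse to the spines. It is mostly above $H_t$ for $t$ near $0$ and mostly below $H_t$ for $t$ near $1$. Choose the sweepouts as in Lemma~\ref{Lends} for the compact interval in between.

For every $t$ in this interval, $H_t\cap N$ is a test surface with $b=0$, provided $\eta(L)$ is thin enough. It meets the regular levels in circles only, so (C2) and $(*)$ are automatic. By Lemma~\ref{Llevel}, (C3) holds with a constant in place of $y$. By Lemma~\ref{Lcross}(2), $H_t$ does not split $F$. Thus for each $t$ some $F_s$ is mostly above or mostly below $H_t$. The two corresponding sets of $t$ are open and non-empty and cover the interval, so they intersect.
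\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tgeneric}]
Suppose first that $M$ contains an essential sphere, and choose one that meets $\Lambda$ minimally. It has no trivial arc in any transverse surface in $E$. By Proposition~\ref{Ptaut}, it misses $L$ and meets some level of each window in trivial and peripheral circles only. After surgery along the trivial circles, one of the resulting spheres is still essential. This sphere has no peripheral circle, since an innermost one would compress $P$. So it lies in $X$, which is irreducible. This contradiction shows that $M$ is irreducible.

Now form a chain from distinct levels of $f$. For each window $F$ take a level $\Sigma_F$ given by Lemma~\ref{Lspan}, and for each free torus $T$ take the level $\Sigma_T$ that contains the core of the filling. This chain has genus at most $g(M)$, and by Lemma~\ref{Lsurger} the surgeries below preserve this bound.

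Let $F_a$ be mostly above $\Sigma_F$ and let $F_{a'}$ be mostly below it. Delete collars from the product between them, to obtain a product $Q$ whose two ends meet $\Sigma_F$ in trivial circles only. Then $\Sigma_F$ meets the vertical annuli of $Q$ in circles. Surger $\Sigma_F$ along its trivial circles in $\partial Q$, and then compress it maximally inside $Q$. Now $\Sigma_F\cap Q$ is incompressible, its boundary consists of cores of the vertical annuli, and it separates the two ends of $Q$. By \cite[Proposition 3.1]{W}, its components are spheres, $\partial$-parallel annuli and horizontal surfaces. So at least one is horizontal.

These surgeries take place near $Q$, so they do not affect the cores or the corresponding products for the other windows. After treating every window, and applying an isotopy supported near the sweepouts, we have $F\subset\Sigma_F$ for all $F$. This proves (1).

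Next compress the chain in $X$ until its intersection with $X$ is incompressible. Let $S$ be $\Sigma_T\cap X$ with its spheres discarded. Its boundary consists of two curves on $T$ whose slope is the framing $\lambda$ of the core. If they bound a $\partial$-parallel annulus in $S$, then a component of $\Sigma_T$ is a torus bounding a solid torus with the core as a longitude. We isotope this torus to $T$.

Otherwise $S$ is $\partial$-incompressible along $T$. Isotope it in $X$ to meet $\Lambda_0$ minimally. Then it is a test surface with $b=0$ that satisfies the hypothesis of Lemma~\ref{Lcount} for every $j$. It misses the windows, so $z\le C$ by Lemma~\ref{Lcut}. By Lemma~\ref{Lcount} all the $n_j$ are bounded, and \eqref{Elength} gives $\|\lambda\|\le C_0$ for a constant $C_0$. This proves (2).
\end{proof}

\section{Windows of small distance}\label{Salg}

We store curves and arcs on a fixed surface by their normal coordinates. We use the following polynomial-time operations.

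\begin{enumerate}
\item[(A1)] One can apply a word to a curve or arc, find the components of a multicurve, put two multicurves in minimal position, and compute subarcs and the parallel classes of the arcs into which one cuts the other \cite{AHT, SSS, EN, La2}.
\item[(A2)] Given a multicurve or arc system, one can find a word that carries it, up to multiplicities, to a member of a fixed finite list \cite{Be, Dy}. By repetition, the same holds for boundedly many curves and arcs with bounded intersection numbers. In particular, a mapping class of the surface or of a fixed subsurface can be written as a word, given the images of a fixed system of curves and arcs that determines it.
\item[(A3)] One can find a geodesic between two vertices of the curve graph \cite{BW}. If $\xi(F)\le4$, this is done by continued fractions.
\item[(A4)] A normal curve or arc can be written as a straight-line program in the edges it crosses \cite{SSS}. In a fixed hyperbolic group with a fixed generating set, a straight-line program for an element can be converted into one for its shortlex geodesic representative \cite{HLS}.
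\end{enumerate}

On a closed surface these operations use a marked point. There we keep the weight of a curve within a constant factor of the minimum by rebuilding it from its Dehn--Thurston coordinates, which are determined by finitely many intersection numbers. We can test whether a curve belongs to $\A$, by (A1) for a twisted side and by (A4) in $\pi_1(V)$ for a compressible side.

Give $F$ a hyperbolic metric, if it is not a torus, and represent curves by geodesics. For a twisted side we choose the metric to be $\sigma$-invariant. Suppose subarcs $a_0,b_0$ of two simple closed geodesics meet in exactly three points. Their union cannot be homotoped into a disk or a collar, because in the corresponding cover two lifts of simple closed geodesics meet at most twice. There are finitely many such configurations up to homeomorphism. So $a_0\cup b_0$ carries an essential non-peripheral simple closed curve with bounded multiplicity. We call it a \textbf{loop} of $(a_0,b_0)$. The same holds on $F/\sigma$.

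The next lemma is a version of the bicorn argument of \cite{PS}, and its last step follows \cite{Bo}.

\begin{lemma}\label{Lbicorn}
For each $k$ there is a constant $C(k)$ such that the following holds. If subarcs $a_0\subset a$ and $b_0\subset b$ of two curves meet at least three times, and a curve $D$ meets $a_0\cup b_0$ at most $k$ times, then $D$ lies within $C(k)$ of $[a,b]$.
\end{lemma}
\begin{proof}
Let $B(a,b)$ be the set of loops of all pairs of subarcs of $a$ and $b$. The curve $D$ has bounded intersection with one of them, so it suffices to show that $B(a,b)$ is close to $[a,b]$.

Let $\gamma$ be a loop of $(a_0,b_0)$ and let $c$ be another curve. Either $c$ meets $a_0\cup b_0$ at most four times, or a subarc of $c$ meets one of $a_0,b_0$ three times and the other at most three times. So $\gamma$ is within a constant $C_2$ of $\{c\}\cup B(a,c)\cup B(c,b)$. Since $B(a,b)=\emptyset$ for adjacent curves, repeated halving puts $B(a,b)$ within $C\log(d(a,b)+2)$ of $[a,b]$.

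Among all geodesics of length at most $n$, choose $[a,b]$ and $\gamma\in B(a,b)$ to maximize $\delta=d(\gamma,[a,b])$. Let $a',b'\in[a,b]$ lie at distance $2\delta+3C_2$ on either side of a point nearest to $\gamma$, or at the endpoints if these come first. Then $\gamma$ is within $2C_2$ of $\{a',b'\}\cup B(a,a')\cup B(a',b')\cup B(b',b)$. By maximality it is not this close to $B(a,a')$ or $B(b',b)$. Hence $\delta\le C\log(\delta+2)+C$, which bounds $\delta$ independently of $n$.
\end{proof}

\begin{lemma}\label{Lproject}
Let $\A$ be the set of a side. Given a curve $\alpha$, one can find in polynomial time a curve $D\in\A$ that lies within $C$ of $[\alpha,D^*]$ for every $D^*\in\A$.
\end{lemma}
\begin{proof}
If the side is rigid or is a torus, then $\A$ is finite and there is nothing to do. For a compressible side put $\sigma=\mathrm{id}$. For $D\in\A$, write $\hat D=D\cup\sigma D$ and $n(D)=i(\hat D,\alpha)$.

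\smallskip\noindent
\emph{Claim.} There is a constant $C_3$ such that, if $D,D^*\in\A$ meet more than $C_3$ times, then there are $D'\in\A$ and an arc $\omega\subset D^*$ with the following properties. The arc $\omega$ meets $\hat D$ at most $C_3$ times. The graph $\hat D\cup\omega\cup\sigma\omega$ carries $\hat D'$ with multiplicity at most $C_3$. The part of $\hat D'$ that runs along $\hat D$ crosses $\alpha$ at most $n(D)/2$ times.

\smallskip
For a compressible side, an outermost arc of intersection of the two disks gives an arc $\omega\subset D^*$ that cuts $D$ into two arcs. Each of them, together with $\omega$, is a member of $\A$. We use the one that meets $\alpha$ less often.

For a twisted side we work in $F/\sigma$. Take an arc of the image of $D^*$ that crosses the image of $D$ exactly $k$ times. Some three crossings, consecutive along the image of $D$, span an arc that meets the image of $\alpha$ at most $3n(D)/k$ times. Take a loop of these two arcs, and let $D'$ be a component of its preimage. If $k$ is a large enough constant, the claim follows.

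\smallskip
Now suppose that $D\in\A$ is farther than a large constant from $[\alpha,D^*]$, for some $D^*\in\A$. Then $D$ is also far from $[\alpha,\sigma D^*]$, the number $n(D)$ is large, and the claim applies. Put $k=32C_3$, and divide $\alpha$ into at most $2n(D)/k$ arcs that each meet $\hat D$ at most $k$ times. By Lemma~\ref{Lbicorn}, any such arc meets each of $\omega$ and $\sigma\omega$ at most twice. So
\[ n(D')\le \tfrac12 n(D)+4C_3\cdot 2n(D)/k=\tfrac34n(D). \]
Let $\Gamma$ be the union of $\hat D$ and one arc from each parallel class of $\alpha-\hat D$. This graph fills $F$ and has boundedly many edges. By Lemma~\ref{Lbicorn} again, $D'$ crosses $\Gamma$ at most $C$ times. So $D'$ belongs to a bounded list of curves, each homotopic to a bounded edge path in $\Gamma$. This list does not depend on $D^*$, and we can compute it by (A1).

The algorithm starts with a fixed $D\in\A$. While $D$ and $\alpha$ fill and the list contains some $D'\in\A$ with $n(D')\le\frac34n(D)$, it replaces $D$ by $D'$. When it stops, $D$ has the required property. The number of steps is linear in the size of the input. The length of $D'$ is at most $C$ times the sum of the lengths of $D$ and $\alpha$, so all coordinates have polynomially many digits.
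\end{proof}

\begin{lemma}\label{Lstandard}
Let $\A$ be the set of a side. Given $D\in\A$, one can find in polynomial time a word $\psi$ such that $\psi^{-1}(D)$ is within $C$ of a fixed curve, and $\psi$ extends to a homeomorphism of $X$ that fixes the rest of $\partial X$.
\end{lemma}
\begin{proof}
If the side is rigid or is a torus, take $\psi=1$.

\smallskip\noindent
\emph{Case a. The side is twisted.} Fix $\beta\in\A$. If $\hat D$ and $\hat\beta$ do not fill, take $\psi=1$. Otherwise let $\Gamma$ be the union of $\hat D$ and those arcs of $\hat\beta-\hat D$ that lie on a complementary region other than a rectangle. This graph is $\sigma$-invariant, fills $F$, and has bounded size. There are finitely many such graphs up to $\sigma$-equivariant homeomorphisms that fix $\partial F$. By (A2) and a finite search, we find a word that carries a member of a fixed list to $\Gamma$ and agrees with such a homeomorphism up to twists about $\partial F$. We read off the necessary correction from its commutator with $\sigma$, which is a product of boundary twists. An equivariant homeomorphism fixing $\partial F$ extends over $J$, and then by the identity over $X$.

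\smallskip\noindent
\emph{Case b. The side is compressible.} We use tracks, as in \cite{Du}. Suppose that the fundamental group of a triangulated surface maps to a fixed free product of surface groups and free groups, the map being given by straight-line programs. Map the vertices of the universal cover equivariantly to vertices of the Bass--Serre tree. By (A4) we can compute the distance between the images of the ends of each edge. These distances are the normal coordinates of the \emph{track}, which is the preimage of the midpoints of the edges of the tree. Its closed components lie in the kernel, and the group of each complementary region fixes a vertex.

Let $G_1,\dots,G_k$ be the components of $V\cap G$. Then $\pi_1(V)$ is the free product of the groups $\pi_1(G_i)$ and a free group. By (A2), we can triangulate $F$ so that $D$ and the components of $\partial F$ are edges. Send each boundary vertex to the vertex of the tree fixed by its boundary loop. The track is then a union of circles that misses $D$. Let $\mathcal D$ consist of $D$ and the essential components of the track, without repetition. Cut $V$ along the disks that $\mathcal D$ bounds. Each component is a compression body whose group is conjugate into some $\pi_1(G_i)$ or is trivial, so it is a product $G_i\times I$ or a ball. Thus $\mathcal D$ is a complete disk system for $V$.

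Label the regions of $F-\mathcal D$ by the corresponding $G_i$, using (A4). There are finitely many labelled complete systems up to $\Mod(F)$. By (A2) we find a word $\psi_1$ that carries one of a fixed list of them, say $\mathcal D_0$, to $\mathcal D$. It extends over $V$ and induces a mapping class $\theta_i$ on each $G_i$. Using the retraction $\pi_1(V)\to\pi_1(G_i)$, we obtain straight-line programs for the action of $\theta_i$ on loops and on arcs between boundary base points.

Next we write $\theta_i$ as a word. If $G_i$ has boundary, free reduction gives the normal coordinates of the images of arcs, and (A2) applies. If $G_i$ is a torus, we use homology. Otherwise let $c$ be a fixed separating curve in $G_i$, and form the track of the composite
\[\pi_1(G_i)\xrightarrow{\ \theta_i\ }\pi_1(G_i)\longrightarrow\pi_1(G_i)/\langle\!\langle c\rangle\!\rangle. \]
A compression body with a single separating 2-handle has only one essential disk. So the essential components of this track are copies of $\theta_i^{-1}(c)$. A filling set of such curves $c$ determines $\theta_i$ up to a finite group. We find the candidates by (A2) and distinguish them by their action on homology.

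Finally, lift each $\theta_i^{-1}$ to $F$ using twists about curves that miss $\mathcal D_0$, and precompose $\psi_1$ with these lifts. The result still carries $\mathcal D_0$ to $\mathcal D$. It extends over $V$ so as to fix every $G_i$, and hence it extends over $X$.
\end{proof}

\begin{proposition}\label{Pwindow}
Fix a reduced template, a window $F$ and a number $K$. There is a polynomial-time test which accepts $p$ only if $d_F(p)\ge K$, and such that the set of rejected parameters reduces.
\end{proposition}
\begin{proof}
Suppose first that $F$ is not fibered. Take any $\alpha\in\A_0$. Apply Lemma~\ref{Lproject} to $\alpha$ and $\A_1$ to get $D_1$, and then to $D_1$ and $\A_0$ to get $D_0$. Let $a_0\in\A_0$ and $a_1\in\A_1$ realize $d_F(p)$. The curve $D_1$ is close to $[\alpha,a_1]$, so it is close to $[\alpha,a_0]$ or to $[a_0,a_1]$. In the first case $D_0$ is close to $D_1$, because it is close to both $[D_1,\alpha]$ and $[D_1,a_0]$. In the second case we use that $D_0$ is close to $[D_1,a_0]$. In both cases
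\[ d_F(p)\le d(D_0,D_1)\le d_F(p)+C. \]
If $F$ is fibered, let $D_0$ be a midpoint of $[\alpha,\tau\alpha]$ for a fixed curve $\alpha$, and let $D_1=\tau D_0$. The same inequalities hold, by hyperbolicity. We compute $d(D_0,D_1)$ by (A3) and accept if it is at least $K+C$.

Suppose $p$ is rejected. Change $p$ by the homeomorphisms that Lemma~\ref{Lstandard} provides for $D_0$ and $D_1$. If $F$ is fibered, use instead a product homeomorphism of $J$ that makes $D_0$ standard. Now $d(\beta,\phi_F\beta)\le K+C$ for a fixed curve $\beta$.

Compute a geodesic from $\beta$ to $\phi_F\beta$. By (A2), find for each of its edges a word that carries a standard edge to it. Put $1$ before and $\phi_F$ after this list of words. The quotient of two consecutive words carries a standard curve to a standard curve. The classes supported off a curve have finite index in its stabilizer, so we obtain
\[ \phi_F=\psi_0\,\theta_1\,\psi_1\cdots\theta_n\,\psi_n,\qquad n\le K+C. \]
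Here the $\psi_i$ belong to a fixed finite set, and $\theta_i$ is supported in $F-\eta(\gamma_i)$ for a curve $\gamma_i$ from a fixed finite set. By (A2), we write $\theta_i$ as a word on each component of $F-\eta(\gamma_i)$.

Take $n$ parallel copies of $F$, and absorb the regluings $\psi_i$ between and beside them into $M_0$. Replace $F$ by the components of $F-\eta(\gamma_i)$ in the $i$-th copy. All these new windows have smaller $\xi$ than $F$, and only finitely many templates arise.
\end{proof}

\section{Proof of the main theorem}\label{Sproof}

We prove the following statement by induction on complexity: \emph{for every template there is a polynomial-time algorithm which takes a parameter $p$ and lists the prime summands of $M(p)$, each with a Heegaard splitting of minimal genus.} We omit summands of genus zero.

Suppose the template is elementary. If $X$ is closed, there is only one manifold, and the answer is stored in the algorithm. If $X$ is a solid torus, then $M(p)$ has an evident splitting of genus one, and it is $S^3$ exactly when its first homology vanishes. Otherwise $X$ fibers over a disk with two exceptional fibers of multiplicity two. Let $r$ be the fiber. If $i(\mu_T,r)=0$, then $M(p)=\mathbb{RP}^3\#\mathbb{RP}^3$. If $i(\mu_T,r)=1$, then $M(p)$ has genus one. If $i(\mu_T,r)\ge2$, then $M(p)$ is irreducible with non-cyclic fundamental group, and a vertical splitting of genus two is minimal. In all these cases the Euclidean algorithm gives the required words.

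Whenever a set of parameters reduces, we call the algorithms for the finitely many simpler templates involved. These exist by induction, and we make boundedly many calls on inputs of polynomial size. By Lemma~\ref{Lreduce}, we may therefore suppose that the template is reduced.

Let $C_0$ and $K$ be given by Theorem~\ref{Tgeneric}. For each type that contains a $K$-generic parameter, we store one such parameter $p_0$, together with the chain that the theorem provides. Given $p$, we proceed as follows.

\begin{enumerate}
\item Make $p$ normal.
\item If $\|\mu_T\|<K$ for some $T$, fill $T$. This gives one of finitely many templates with the same windows and fewer free tori.
\item Apply Proposition~\ref{Pwindow} to each window. If some test rejects $p$, pass to the simpler template that it provides.
\item Otherwise $p$ is $K$-generic, so $M(p)$ is irreducible. Compute the type of $p$ and look up $p_0$. As explained after Theorem~\ref{Tgeneric}, $M(p)$ has the same Heegaard genus as $M(p_0)$, and is obtained from it by regluing along the stored chain. The regluing maps are words that we can compute from $p$. Lemma~\ref{Lreglue} converts them into a splitting of $M(p)$ of minimal genus.
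\end{enumerate}

This completes the induction. Now fix $g\ge1$, and apply the statement to the template consisting of $S^3$ with its genus $g$ Heegaard surface as the only window. Its parameters are exactly the gluing maps of genus $g$ Heegaard splittings, and by (A2) a Heegaard diagram can be converted into such a parameter. We obtain the prime summands of $M$, with their minimal splittings, in polynomial time. Heegaard genus is additive under connected sum \cite{Ha}, so the connected sum of these splittings has minimal genus. This proves Theorem~\ref{Tmain}.

For Corollary~\ref{Csphere}, note that $M=S^3$ exactly when the genus is zero. When the genus is one, the resulting gluing map identifies $M$ as $S^2\times S^1$ or as a specific lens space. \qed

\end{document}
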